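\documentclass[a4paper,twoside,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{gapquestion}{Gap Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}
\title{The fundamental gap of the interacting lattice Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fundamental gap of a Bose gas with convex on-site interaction, on any finite connected graph and in any external potential: it equals the distance from the chemical potential to the nearest of the energies needed to add one particle. Consequently, outside a small set of chemical potentials, the gap is at least of the order of the inverse volume. No dilution or weak coupling is assumed. For the Bose--Hubbard model we also prove the sharp inequality that the gap at fixed particle number is at least the charge gap. The proofs rest on a form of log-concavity which is preserved by the many-body heat flow, and on a comparison between two copies of the gas.
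\end{abstract}

\maketitle

\section{Introduction}

We study bosons hopping on a finite set $\Lambda$ of $m\geq2$ sites. The hopping amplitudes form a symmetric matrix $J$ with $J_{xy}\geq0$ and $J_{xx}=0$, and the graph with edges $\{xy:\ J_{xy}>0\}$ is assumed connected. The energy of $n$ particles at the site $x$ is $W_x(n)\in\RR\cup\{+\infty\}$, where $W_x(0)=0$ and $W_x(1)<\infty$. Our standing hypothesis is that each $W_x$ is \emph{convex} on $\NN=\{0,1,2,\dots\}$. Let $\kappa_x=\sup\{n:\ W_x(n)<\infty\}$ and $N_*=\sum_x\kappa_x\leq\infty$. A configuration $\alpha\in\NN^\Lambda$ is \emph{admissible} if $\alpha_x\leq\kappa_x$ for every $x$.

States will be written as real polynomials in variables $(z_x)_{x\in\Lambda}$. Distinct monomials are orthogonal and $\langle z^\alpha,z^\alpha\rangle=\alpha!$, so that $z_x$ creates a particle, its adjoint $\partial_x$ removes one, and $n_x=z_x\partial_x$ counts them. On the span $\PP$ of the admissible monomials the Hamiltonian is
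\begin{equation}\label{eq:H}
H=-\sum_{x,y}J_{xy}\,z_x\partial_y+\sum_xW_x(n_x),
\end{equation}
where any inadmissible monomial produced by the first sum is discarded. The main example is the \emph{Bose--Hubbard model}
\begin{equation}\label{eq:BH}
W_x(n)=V_xn+\tfrac12U_x\,n(n-1),\qquad V_x\in\RR,\quad 0\leq U_x\leq\infty .
\end{equation}
If every $U_x$ is infinite this is the \emph{hard-core} gas, equivalently the spin-$\frac12$ XY model in an arbitrary longitudinal field.

The operator $H$ commutes with $\hat N=\sum_xn_x$. On the space $\PP_N$ of states with $N$ particles it has eigenvalues $E_0(N)<E_1(N)\leq\cdots$; the lowest is simple by the Perron--Frobenius theorem. Put
\begin{equation}\label{eq:defs}
\gamma_N=E_1(N)-E_0(N),\qquad \mu_N=E_0(N)-E_0(N-1),\qquad \delta_N=\mu_{N+1}-\mu_N .
\end{equation}
These are the \emph{neutral gap}, the \emph{addition energy} and the \emph{charge gap}. If $W_x(n)/n\to\infty$ for every $x$, then $H-\mu\hat N$ has discrete spectrum for each chemical potential $\mu\in\RR$. The \emph{fundamental gap} $\Gamma(\mu)$ is the difference between its first two eigenvalues, counted with multiplicity.

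The Bose gas is one of the sources of the gap problem. It was in a study of condensation in the ideal gas that van den Berg \cite{vdB} proposed a lower bound for the gap of a convex container. Following work of Singer, Wong, Yau and Yau \cite{SWYY} and many others, the conjecture was settled in \cite{AC}.

\begin{theorem}[Andrews--Clutterbuck]\label{thm:AC}
On a convex domain of diameter $D$ in $\RR^n$, the first two Dirichlet eigenvalues of $-\Delta+V$ with $V$ convex differ by at least $3\pi^2/D^2$.
\end{theorem}

This theorem has since been made quantitative \cite{ABF}, and has counterparts on spheres \cite{SWW}, on horoconvex domains \cite{DENW} and for the $p$-Laplacian \cite{CH}. As far as the gas is concerned, all of these results describe particles which do not interact. A short-range repulsion is not a convex function of the positions, and the diameter of the configuration space grows with the number of particles.

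For an interacting gas the gap could a priori be exponentially small in the volume, as happens when two ordered states compete. The phase diagram of Fisher, Weichman, Grinstein and Fisher \cite{FWGF} is built on a different picture, in which the gap of an insulating state is the cost of adding or removing one particle. This suggests the following.

\begin{gapquestion}
Is the fundamental gap of $H-\mu\hat N$ determined by the ground state energies $E_0(N)$ alone? How small can it be?
\end{gapquestion}

There is one classical case in which the answer can be read off, because the particles behave as free fermions \cite{LSM}.

\begin{theorem}[Lieb--Schultz--Mattis]\label{thm:LSM}
For the hard-core gas on a path, $\mu_1<\dots<\mu_m$ are the one-particle eigenvalues, and the eigenvalues of $H$ are the sums of subsets of these. In particular $\gamma_N=\delta_N$ and $\Gamma(\mu)=\min_N|\mu-\mu_N|$.
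\end{theorem}

In higher dimensions, the low spectrum of the Bose gas is understood in the mean-field and Gross--Pitaevskii limits \cite{Sei,BBCS}. On the lattice, expansions control the insulating phase when the hopping is weak \cite{FFU,Yar}, and reflection positivity applies at half filling \cite{ALSSY}. For the Heisenberg ferromagnet the gap is that of one particle \cite{CLR}, a result which depends on the rotational symmetry of that model. The partition function of the XY ferromagnet can be approximated in polynomial time \cite{BG}, and recent preprints \cite{WBGL,RT} relate the Lee--Yang property of spin systems to a gap proportional to an applied field. The inequality $\delta_N\geq\gamma_N$, opposite to the one proved here, holds for fractional quantum Hall systems \cite{LNWY}. Even the convexity of $E_0(N)$ in $N$ is not automatic: it fails for electrons \cite{DLN}. We know of no earlier lower bound, polynomial in the volume, for the gap of \eqref{eq:BH} at general density and coupling in dimension two or more.

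The proof of Theorem \ref{thm:AC} shows that the heat flow preserves a strong form of log-concavity, and converts this into a decay rate by comparing values at two points. We keep this plan, but we ask for log-concavity in the variables $z_x$ rather than in the positions of the particles. The relevant notion is due to Br\"and\'en and Huh \cite{BH}; see also \cite{ALOV}. A homogeneous polynomial with non-negative coefficients is \emph{Lorentzian} if it, and each of its iterated derivatives in non-negative directions, is log-concave or identically zero on the positive orthant. Convexity of $W_x$ is what makes the heat flow preserve this class. The use of such classes along a flow goes back to Suzuki and Fisher \cite{SF} for quantum spins, and to Borcea, Br\"and\'en and Liggett \cite{BBL} for the exclusion process.

To extract a gap we evolve states with $N-1$, $N$ and $N+1$ particles together, joining them into a single polynomial by means of two passive variables. If two states with $N$ particles both decayed too slowly, a Hessian of this polynomial would acquire two positive eigenvalues, which log-concavity forbids.

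Our main result answers the Gap Question.

\begin{theorem}\label{thm:formula}
Suppose that each $W_x$ is convex and that $W_x(n)/n\to\infty$. Then the addition energies are non-decreasing, and for every $\mu\in\RR$
\begin{equation}\label{eq:formula}
\Gamma(\mu)=\min_{N}|\mu-\mu_N| .
\end{equation}
\end{theorem}

Let $\cN(\mu)=\#\{N\geq1:\ \mu_N\leq\mu\}$. By the monotonicity just stated, this is the number of particles in the ground state of $H-\mu\hat N$ (the largest such number, if the ground state is degenerate).

\begin{corollary}\label{cor:typical}
Under the same hypotheses:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\Gamma(\mu)\geq g$ if and only if $\cN$ is constant on $(\mu-g,\mu+g)$.
\item For $\ep>0$ and $M\in\RR$, the set $\{\mu\leq M:\ \Gamma(\mu)<\ep\}$ has Lebesgue measure at most $2\ep\,\cN(M+\ep)$.
\item For the model \eqref{eq:BH} with $U_x\geq U>0$ we have $\cN(\mu)\leq m\left(1+2(\mu-\mu_1)_+/U\right)$.
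\end{enumerate}
\end{corollary}

Part (i) says that a gas is gapped exactly when it is incompressible. Parts (ii) and (iii) say that on any bounded range of $\mu-\mu_1$ the gap is at least $c\eta/m$ outside a set of measure $\eta$, where $c>0$ depends only on $U$ and the range, and $0<\eta<1$. This holds in every phase and for every realization of a random potential. For a box of diameter $D$ in $\ZZ^d$ the bound is of order $D^{-d}$. The order $1/m$ cannot be improved in general.

Theorem \ref{thm:formula} comes from a bound for the gap at each fixed particle number.

\begin{theorem}\label{thm:neutral}
If each $W_x$ is convex, then $0\leq\delta_N\leq2\gamma_N$ for $1\leq N<N_*$.
\end{theorem}

This in turn follows from our log-concavity result. Here and below, operators act on the variables $z$ and treat $w_1,w_2$ as constants.

\begin{theorem}\label{thm:logconc}
Suppose that each $W_x$ is convex. If $f\in\PP[w_1,w_2]$ is Lorentzian in $(w_1,w_2,z)$, then so is $\E^{-tH}f$ for every $t\geq0$.
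\end{theorem}

Applying this to a monomial and letting $t\to\infty$ shows that each ground state of $H$ is Lorentzian, which is the analogue of the log-concavity of the first eigenfunction. For the Bose--Hubbard model a second argument removes the factor $2$ from Theorem \ref{thm:neutral}.

\begin{theorem}\label{thm:sharp}
For the Bose--Hubbard model \eqref{eq:BH} and $1\leq N<N_*$,
\[
E_1(N)-E_0(N)\ \geq\ E_0(N+1)+E_0(N-1)-2E_0(N).
\]
\end{theorem}

Thus a particle and a hole never form a bound state below the charge gap. By Theorem \ref{thm:LSM}, equality holds for hard-core bosons on a path, for every potential and every $N$. The statement is similar in spirit to the absence of even bound states in $\varphi^4$ theories \cite{Spe}, which rests on the Lebowitz inequality \cite{Leb}. Our proof applies the Perron--Frobenius theorem to pairing diagrams. Such diagrams underlie the loop representations of spin systems (see \cite{Uel}), and were used in this way in \cite{NSS} to order the energy levels of the ferromagnetic chain.

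We should be clear about what is not proved. For nearest-neighbour hopping on a box without external potential, one expects $\gamma_N\geq c/D^2$ for \emph{every} $N$. We reduce a polynomial bound of this kind to a lower bound for $\delta_N$, but we obtain the latter only for most chemical potentials. Bounds valid for every $N$ are given in Section \ref{sec:examples} when the hopping has long range. We do not treat the continuum gas.

Infinite values of $W_x$ are handled by approximation. Replace $W_x(n)$ by $W_x(\min\{n,\kappa_x\})+k(n-\kappa_x)_+$, which is finite, and convex for large $k$. In each degree the resulting Hamiltonian is a matrix $H^0+kG$, where $G\geq0$ is diagonal with kernel $\PP_N$. As $k\to\infty$ its lowest $\dim\PP_N$ eigenvalues converge to those of $H$, and its heat flow applied to an element of $\PP_N$ converges to that of $H$. The same holds when some of the $U_x$ in \eqref{eq:BH} tend to infinity. It therefore suffices to prove Theorems \ref{thm:logconc} and \ref{thm:sharp} when every $W_x$ is finite.

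In Section \ref{sec:general} we prove a gap estimate for any flow which preserves Lorentzian polynomials. Section \ref{sec:implication} deduces Theorems \ref{thm:formula} and \ref{thm:neutral} from it, assuming Theorem \ref{thm:logconc}, which is proved in Section \ref{sec:logconc}. Section \ref{sec:sharp} contains the proof of Theorem \ref{thm:sharp}, and Section \ref{sec:examples} gives examples and extensions.

\section{A gap estimate for flows preserving log-concavity}\label{sec:general}

We use the following results from \cite{BH}, Sections 2 and 3. The zero polynomial is counted as Lorentzian.
\begin{enumerate}[label={(L\arabic*)}]
\item\label{L1} The Lorentzian polynomials of a given degree in given variables form a closed set. Linear forms with non-negative coefficients are Lorentzian. The class is preserved by products, by partial derivatives, and by linear substitutions with non-negative coefficients.
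\item\label{L2} A quadratic form with non-negative coefficients is Lorentzian if and only if its Hessian has at most one positive eigenvalue.
\item\label{L3} If $c_0,\dots,c_d>0$, then $\sum_k\binom dkc_ks^ku^{d-k}$ is Lorentzian if and only if $c_k^2\geq c_{k-1}c_{k+1}$ for $0<k<d$.
\item\label{L4} Let $T$ be a linear operator which preserves total degree on the space of polynomials in $s_1,\dots,s_p$ of degree at most $d_i$ in $s_i$. If its \emph{symbol} $T\left[\prod_i(s_i+u_i)^{d_i}\right]$ is Lorentzian in $(s,u)$, then $T$ maps Lorentzian polynomials to Lorentzian polynomials (\cite[Theorem 3.2]{BH}).
\end{enumerate}

The next theorem does not use the form \eqref{eq:H} of the Hamiltonian. Only the capacities $1\leq\kappa_x\leq\infty$ defining $\PP$ are fixed.

\begin{theorem}\label{thm:general}
Let $H$ be a symmetric operator on $\PP$ which preserves each $\PP_N$. Suppose that
\begin{enumerate}[label={\arabic*.}]
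\item on each $\PP_N$ the matrix of $H$ in the monomial basis is irreducible, with non-positive off-diagonal entries;
\item for every $t\geq0$, $\E^{-tH}$ maps Lorentzian elements of $\PP[w_1,w_2]$ to Lorentzian polynomials.
\end{enumerate}
Then the quantities \eqref{eq:defs} satisfy $0\leq\delta_N\leq2\gamma_N$ for $1\leq N<N_*$.
\end{theorem}

\begin{proof}
Write $E_0=E_0(N)$, $E_1=E_1(N)$ and $E_\pm=E_0(N\pm1)$. By the first hypothesis, the ground state in each $\PP_j$ is simple and can be taken to have positive coefficients. Let $\Psi$ and $\Phi$ be orthonormal eigenvectors in $\PP_N$ for $E_0$ and $E_1$.

The ratio $\langle z^\alpha,\Phi\rangle/\langle z^\alpha,\Psi\rangle$ is not constant over the admissible $\alpha$ of degree $N$. Any two such configurations can be joined through admissible ones by moving one particle at a time from a site with too many to a site with too few. Hence there are a configuration $\sigma$ of degree $N-1$ and sites $x_1\neq x_2$ such that the monomials $g_i=z_{x_i}z^\sigma$ are admissible and
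\begin{equation}\label{eq:minor}
\langle g_1,\Phi\rangle\langle g_2,\Psi\rangle-\langle g_2,\Phi\rangle\langle g_1,\Psi\rangle\neq0 .
\end{equation}
Since $x_1\neq x_2$, the monomial $g=z_{x_1}z_{x_2}z^\sigma$ is admissible too.

Consider
\[
f=(w_1+z_{x_2})(w_2+z_{x_1})\,z^\sigma=w_1w_2z^\sigma+w_1g_1+w_2g_2+g .
\]
This is a product of non-negative linear forms. By the second hypothesis and \ref{L1}, the quadratic form $\partial_z^\sigma\,\E^{-tH}f$ is Lorentzian. Note that $\partial^\beta h=\langle z^\beta,h\rangle$ whenever $h$ is homogeneous of degree $|\beta|$. So the Hessian of our quadratic form, restricted to the variables $(w_1,w_2,z_{x_1},z_{x_2})$, is
\[
Q(\xi,\eta)=2a\,\xi_1\xi_2+2\sum_{i,j}B_{ij}\xi_i\eta_j+\sum_{i,j}C_{ij}\eta_i\eta_j,\qquad \xi,\eta\in\RR^2,
\]
where
\[
a=\langle z^\sigma,\E^{-tH}z^\sigma\rangle,\qquad
B_{ij}=\langle g_i,\E^{-tH}g_j\rangle,\qquad
C_{ij}=\langle z_{x_i}z_{x_j}z^\sigma,\E^{-tH}g\rangle .
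\]
All of these coefficients are non-negative. By \ref{L2}, there is no plane on which $Q$ is positive definite.

The spectral theorem gives positive constants $c$ and $c'$, independent of $t\geq0$, such that
\begin{gather}
a\leq c'\E^{-tE_-},\qquad B_{ij}\leq c'\E^{-tE_0},\qquad C_{ij}\leq c'\E^{-tE_+},\label{eq:upper}\\
a\geq c\,\E^{-tE_-},\qquad C_{12}\geq c\,\E^{-tE_+},\qquad \sum_{i,j}B_{ij}\xi_i\xi_j\geq c\,\E^{-tE_1}|\xi|^2 .\label{eq:lower}
\end{gather}
The first two bounds in \eqref{eq:lower} hold because $a$ and $C_{12}=\langle g,\E^{-tH}g\rangle$ are diagonal entries of the heat kernel and the ground states have positive coefficients. For the third, put $h=\xi_1g_1+\xi_2g_2$. Then
\[
\langle h,\E^{-tH}h\rangle\geq\E^{-tE_1}\left(\langle h,\Psi\rangle^2+\langle h,\Phi\rangle^2\right),
\]
and the bracket is a positive definite form in $\xi$ by \eqref{eq:minor}.

We now test $Q$ on two planes. The first is spanned by $((1,1),0)$ and $(0,(1,1))$. On each of these vectors $Q$ is positive, so the determinant of $Q$ on this plane cannot be positive:
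\[
2a\sum_{i,j}C_{ij}\leq\Big(\sum_{i,j}B_{ij}\Big)^2 .
\]
Using \eqref{eq:upper} and \eqref{eq:lower} and letting $t\to\infty$, we find $E_++E_-\geq2E_0$. This is the inequality $\delta_N\geq0$.

The second plane is $\{(\xi,s\xi):\ \xi\in\RR^2\}$ with $s=\E^{t(E_+-E_-)/2}$. Here
\begin{align*}
Q(\xi,s\xi)&\geq\left(2sc\,\E^{-tE_1}-c'\E^{-tE_-}-2s^2c'\E^{-tE_+}\right)|\xi|^2\\
&=s\left(2c\,\E^{-tE_1}-3c'\E^{-t(E_++E_-)/2}\right)|\xi|^2 .
\end{align*}
If $2E_1<E_++E_-$, this is positive definite for large $t$, which is impossible. Therefore $2E_1\geq E_++E_-$. Subtracting $2E_0$ gives $2\gamma_N\geq\delta_N$.
\end{proof}

\section{Log-concavity implies the gap formula}\label{sec:implication}

\begin{proposition}
Theorem \ref{thm:logconc} implies Theorems \ref{thm:neutral} and \ref{thm:formula}.
\end{proposition}

\begin{proof}
The operator \eqref{eq:H} has non-positive off-diagonal entries. To check irreducibility, it is enough to transfer a particle from a non-empty site $x$ to a site $y$ which is not full, using hops along edges. We argue by induction on the distance from $x$ to $y$, the case of neighbours being clear. Let $x'$ follow $x$ on a shortest path to $y$. If $x'$ is not full, hop from $x$ to $x'$ and then transfer from $x'$ to $y$. If $x'$ is full, do these two things in the opposite order. Thus Theorem \ref{thm:general} applies, and gives Theorem \ref{thm:neutral}.

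Now suppose $W_x(n)/n\to\infty$. By Theorem \ref{thm:neutral} the sequence $\mu_N$ is non-decreasing. Since $E_0(0)=0$, it follows that
\begin{equation}\label{eq:mean}
\mu_N\geq E_0(N)/N .
\end{equation}
The hopping term has norm at most $\|J\|N$ on $\PP_N$, so if $N_*=\infty$ then $\mu_N\to\infty$. Set $\mu_0=-\infty$, and $\mu_{N_*+1}=+\infty$ if $N_*$ is finite. Given $\mu$, choose $N$ with $\mu_N\leq\mu\leq\mu_{N+1}$, and let
\[
d=\min\{\mu-\mu_N,\ \mu_{N+1}-\mu\}=\min_j|\mu-\mu_j| .
\]
The lowest eigenvalue of $H-\mu\hat N$ on $\PP_j$ is $e_j=E_0(j)-\mu j$, and $e_j-e_{j-1}=\mu_j-\mu$. Hence $e_j$ is non-increasing for $j\leq N$ and non-decreasing for $j\geq N$, and
\[
\min_{j\neq N}e_j=e_N+d .
\]
It remains to consider the excited states in $\PP_N$. There are none if $N=0$ or $N=N_*$. Otherwise their eigenvalues are at least $e_N+\gamma_N$, and $\gamma_N\geq\delta_N/2\geq d$. So the first two eigenvalues of $H-\mu\hat N$ are $e_N$ and $e_N+d$, which proves \eqref{eq:formula}.
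\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:typical}]
Both conditions in (i) say that no $\mu_N$ lies in $(\mu-g,\mu+g)$. The set in (ii) is covered by the intervals $(\mu_N-\ep,\mu_N+\ep)$ with $\mu_N\leq M+\ep$. For (iii), note that $\mu_1$ is the lowest one-particle eigenvalue and that $\sum_xn_x^2\geq N^2/m$ on $\PP_N$. Therefore
\[
E_0(N)\geq\mu_1N+\tfrac12UN\left(N/m-1\right).
\]
If $\mu_N\leq\mu$, then \eqref{eq:mean} gives $N\leq m\left(1+2(\mu-\mu_1)/U\right)$.
\end{proof}

\section{Log-concavity along the heat flow}\label{sec:logconc}

We prove Theorem \ref{thm:logconc} by treating the hopping and the interaction separately. As explained in the introduction, we may assume that every $W_x$ is finite. Let $f$ be a Lorentzian polynomial of degree $d$ in $(w_1,w_2,z)$.

\begin{lemma}\label{lem:hop}
For $\tau\geq0$, the polynomial $\exp\big(\tau\sum_{x,y}J_{xy}z_x\partial_y\big)f$ is Lorentzian.
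\end{lemma}

\begin{proof}
The operator in the exponent is differentiation along the vector field $z\mapsto Jz$, so the polynomial in question is $f(w_1,w_2,\E^{\tau J}z)$. The matrix $\E^{\tau J}$ has non-negative entries, and \ref{L1} applies.
\end{proof}

\begin{lemma}\label{lem:int}
For $\tau\geq0$ and $x\in\Lambda$, the polynomial $\E^{-\tau W_x(n_x)}f$ is Lorentzian.
\end{lemma}

\begin{proof}
We apply \ref{L4} with every $d_i$ equal to $d$. The symbol of $\E^{-\tau W_x(n_x)}$ is
\[
\sum_{k=0}^d\binom dk\E^{-\tau W_x(k)}z_x^ku_x^{d-k},
\]
multiplied by a factor $(s+u_s)^d$ for each of the remaining variables $s$. Convexity of $W_x$ says that the sequence $\E^{-\tau W_x(k)}$ is log-concave. So the symbol is Lorentzian by \ref{L3} and \ref{L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:logconc}]
On the finite-dimensional space of homogeneous polynomials of degree $d$, the Lie product formula gives
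\[
\E^{-tH}f=\lim_{k\to\infty}\Big[\exp\Big(\frac tk\sum_{x,y}J_{xy}z_x\partial_y\Big)\prod_x\E^{-\frac tkW_x(n_x)}\Big]^kf .
\]
Each term of this sequence is Lorentzian by Lemmas \ref{lem:hop} and \ref{lem:int}, and the Lorentzian polynomials form a closed set.
\end{proof}

\section{The sharp inequality for the Bose--Hubbard model}\label{sec:sharp}

Theorem \ref{thm:sharp} can be written as
\begin{equation}\label{eq:twocopies}
E_0(N)+E_1(N)\geq E_0(N+1)+E_0(N-1).
\end{equation}
Both sides are energies of two independent copies of the gas. The left side belongs to an antisymmetric state with $N$ particles in each copy, and the right side to a positive state with $N+1$ particles in one copy and $N-1$ in the other. We will show that a single matrix with non-negative off-diagonal entries governs both.

We may assume that every $U_x$ is finite. Use variables $r_x$ for the first copy and $b_x$ for the second, and let $\mathbf H$ be the sum of the two Hamiltonians. Write $k_x=r_x\partial_{r_x}+b_x\partial_{b_x}$ for the total occupation of $x$. The identity
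\[
i(i-1)+j(j-1)=(i+j)(i+j-1)-2ij
\]
gives
\begin{equation}\label{eq:HH}
\begin{aligned}
-\mathbf H={}&\sum_{x,y}J_{xy}\left(r_x\partial_{r_y}+b_x\partial_{b_y}\right)-\sum_x\left(V_xk_x+\tfrac12U_xk_x(k_x-1)\right)\\
&+\sum_xU_x\,r_xb_x\,\partial_{r_x}\partial_{b_x}.
\end{aligned}
\end{equation}
For sites $x$ and $y$, not necessarily distinct, define
\[
p(x,y)=r_xb_y+b_xr_y,\qquad q^+(x,y)=r_xr_y,\qquad q^-(x,y)=r_xb_y-b_xr_y .
\]
For $\bx=(x_1,\dots,x_{2N})\in\Lambda^{2N}$, put
\[
P^\pm(\bx)=q^\pm(x_1,x_2)\prod_{l=2}^Np(x_{2l-1},x_{2l}).
\]
We call the indices $1,\dots,2N$ \emph{slots}, and the pairs $\{2l-1,2l\}$ with $l\geq2$ \emph{arcs}. The polynomial $P^+(\bx)$ has degrees $(N+1,N-1)$ in $(r,b)$, and $P^-(\bx)$ has degrees $(N,N)$.

\begin{lemma}\label{lem:pairing}
There is a real matrix $A$, indexed by $\Lambda^{2N}$ and with non-negative off-diagonal entries, such that for both choices of sign
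\[
-\mathbf H\,P^\pm(\bx)=\sum_{\by}A(\by,\bx)\,P^\pm(\by).
\]
\end{lemma}

\begin{proof}
The polynomial $P^\pm(\bx)$ is obtained from a multilinear form by inserting the vector $\zeta_i=(r_{x_i},b_{x_i})$ in slot $i$. We examine the three sums in \eqref{eq:HH}.

The first sum is a derivation. It changes one entry of $\bx$ from $y$ to $x$, with coefficient $J_{xy}\geq0$. The second sum multiplies $P^\pm(\bx)$ by a scalar, since $k_x$ acts as multiplication by $\#\{i:\ x_i=x\}$. Neither depends on the choice of sign.

For the third sum, the Leibniz rule expresses $\partial_{r_x}\partial_{b_x}P^\pm(\bx)$ as a sum over the unordered pairs of slots $\{i,j\}$ with $x_i=x_j=x$. The pair $\{i,j\}$ contributes the result of applying
\[
\partial_r^{(i)}\partial_b^{(j)}+\partial_b^{(i)}\partial_r^{(j)},
\]
where the superscript indicates the slot which is differentiated. This is then multiplied by $U_xr_xb_x=\frac12U_x\,p(x,x)$. There are three cases.
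\begin{enumerate}[label={{\bf Case \arabic*:}},leftmargin=*]
\item $\{i,j\}=\{1,2\}$. The operator sends $q^+$ to $0$ and $q^-$ to $1-1=0$. There is no contribution for either sign.
\item $\{i,j\}$ is an arc. The operator sends $p$ to $2$, and the contribution is $U_xP^\pm(\bx)$.
\item The two slots belong to different factors. At least one of these factors is an arc. Label the slots, in the same way for both signs, so that $i$ belongs to an arc $\{i,i'\}$, and let $h$ be the factor containing $j$. Differentiating the arc gives
\[
b_{x_{i'}}\,\partial_b^{(j)}h+r_{x_{i'}}\,\partial_r^{(j)}h ,
\]
which is $h$ with $\zeta_{i'}$ inserted in slot $j$. The new factor $p(x,x)$ takes the place of the arc. So the contribution is $\frac12U_xP^\pm(\by)$, where $\by$ is $\bx$ with the entries in slots $i'$ and $j$ exchanged.
\end{enumerate}
In every case the coefficient is non-negative and the same for both signs.
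\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Apply the Perron--Frobenius theorem to $A$ plus a large multiple of the identity. This gives a real eigenvalue $\lambda$ of $A$, at least as large as the real part of every eigenvalue, with an eigenvector $\omega\neq0$ whose entries are non-negative. Irreducibility is not needed for this.

Each $P^+(\bx)$ is a non-zero polynomial with non-negative coefficients, so $\sum_\bx\omega(\bx)P^+(\bx)$ is not zero. By Lemma \ref{lem:pairing} it is an eigenvector of $\mathbf H$ with eigenvalue $-\lambda$. It has degrees $(N+1,N-1)$, and therefore
\begin{equation}\label{eq:lambda}
-\lambda\geq E_0(N+1)+E_0(N-1).
\end{equation}

Let $\mathcal V$ be the span of the $P^-(\bx)$. By Lemma \ref{lem:pairing}, $\mathcal V$ is invariant under $\mathbf H$, and the restriction of $-\mathbf H$ to $\mathcal V$ is a quotient of $A$. Every eigenvalue of this restriction is thus an eigenvalue of $A$. So the eigenvalues of $\mathbf H$ on $\mathcal V$ are at least $-\lambda$.

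Take $\Psi$, $\Phi$, $\sigma$, $x_1$ and $x_2$ as in the proof of Theorem \ref{thm:general}. The state
\[
\Theta=\Phi(r)\Psi(b)-\Psi(r)\Phi(b)
\]
is an eigenvector of $\mathbf H$ with eigenvalue $E_0(N)+E_1(N)$. The polynomial $r^\sigma b^\sigma q^-(x_1,x_2)$ lies in $\mathcal V$, because $r_xb_x=\frac12p(x,x)$. Its inner product with $\Theta$ is twice the left side of \eqref{eq:minor}, and so is not zero. Since $\mathbf H$ is symmetric, the orthogonal projection of $\Theta$ to $\mathcal V$ is a non-zero eigenvector with the same eigenvalue. Hence $E_0(N)+E_1(N)\geq-\lambda$, and \eqref{eq:twocopies} follows from \eqref{eq:lambda}.
\end{proof}

\section{Examples and extensions}\label{sec:examples}

For hard-core bosons on a path with unit hopping and no potential, Theorem \ref{thm:LSM} gives $\mu_N=-2\cos\frac{\pi N}{m+1}$. Then $\Gamma(\mu)\leq\frac{\pi}{m+1}$ throughout $[\mu_1,\mu_m]$, so the order $1/m$ in Corollary \ref{cor:typical} is optimal. Some set of chemical potentials has to be excluded, since $\Gamma(\mu_N)=0$.

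Neither of our structural hypotheses can be dropped. On a single site with $W(1)=1$, $W(2)=0$ and $W(3)=\infty$, we have $\mu_1=1$ and $\mu_2=-1$ but $\Gamma(0)=0$. So \eqref{eq:formula} fails without convexity. For hard-core bosons on a triangle with all hopping amplitudes equal to $-1$, we have $\gamma_1=0$ and $\delta_1=1$. So Theorem \ref{thm:neutral} fails without the sign condition on $J$.

For hard-core particles, an interaction between different sites is allowed if the hopping dominates it. This covers the XXZ model between its two Heisenberg points.

\begin{proposition}\label{prop:XXZ}
Let $H$ be a hard-core Hamiltonian, and let $H'=H+\sum_{\{x,y\}}K_{xy}n_xn_y$, where the sum is over unordered pairs of distinct sites and $|K_{xy}|\leq2J_{xy}$. Then the conclusions of Theorems \ref{thm:formula} and \ref{thm:neutral} hold for $H'$.
\end{proposition}

\begin{proof}
It suffices to check the second hypothesis of Theorem \ref{thm:general}. The operator $H'$ is a sum of multiples of the $n_x$ and of the two-site operators
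\[
h_{xy}=-J_{xy}(z_x\partial_y+z_y\partial_x)+K_{xy}\left(n_xn_y-\tfrac12n_x-\tfrac12n_y\right),
\]
acting on polynomials of degree at most one in each $z_x$. The flow generated by a multiple of $n_x$ rescales a variable. The operator $\E^{-\tau h_{xy}}$ fixes $1$ and $z_xz_y$, and sends $z_x$ to $az_x+bz_y$ and $z_y$ to $bz_x+az_y$, where
\[
a\pm b=\E^{\tau(K_{xy}/2\pm J_{xy})}.
\]
Thus $a+b\geq1\geq a-b>0$ and $b\geq0$. Up to a product of non-negative linear forms, the symbol of $\E^{-\tau h_{xy}}$ is
\[
z_xz_y+u_xu_y+a(z_xu_y+z_yu_x)+b(z_xu_x+z_yu_y).
\]
Its Hessian has eigenvalues $1+a+b$, $1-a-b$, $-1+a-b$ and $-1-a+b$. Only the first is positive. By \ref{L1}, \ref{L2} and \ref{L4}, the operator $\E^{-\tau h_{xy}}$ preserves Lorentzian polynomials. The Lie product formula completes the proof.
\end{proof}

On two sites with no potential we have $\gamma_1=2J_{xy}$ and $\delta_1=2J_{xy}+K_{xy}$. So the range of $K_{xy}$ is optimal, as is the factor $2$ in Theorem \ref{thm:general}.

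Combining this with Theorem \ref{thm:sharp} gives an explicit bound for every particle number.

\begin{corollary}\label{cor:longrange}
For the hard-core gas in an arbitrary potential, and $1\leq N<m$,
\[
\gamma_N\geq\delta_N\geq2\min_{x\neq y}J_{xy}.
\]
In particular, if $\Lambda\subset\RR^d$ has diameter $D$ and $J_{xy}\geq|x-y|^{-s}$ for some $s>0$ and all $x\neq y$, then $\gamma_N\geq2D^{-s}$.
\end{corollary}

\begin{proof}
Let $j=\min_{x\neq y}J_{xy}$, and take $K_{xy}=-2j$ in Proposition \ref{prop:XXZ}. Then $H'=H-j\hat N(\hat N-1)$, so the charge gap of $H'$ is $\delta_N-2j$. This is non-negative, and $\gamma_N\geq\delta_N$ by Theorem \ref{thm:sharp}.
\end{proof}

The constant $2$ is optimal for all $m$ and $N$. To see this, take $J_{xy}=j$ for all $x\neq y$. Let the potential vanish at two sites, tend to $-\infty$ at $N-1$ others, and tend to $+\infty$ at the rest. Then $\gamma_N\to2j$.

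Finally we return to Schr\"odinger operators. The limit of large density gives a sharp diameter bound for a family of potentials which can be arbitrarily far from convex. For this model the classical correlation inequalities for plane rotors, beginning with \cite{Gin}, may offer another route.

\begin{corollary}\label{cor:rotor}
On the torus $(\RR/2\pi\ZZ)^m$, of diameter $D=\pi\sqrt m$, the first two eigenvalues of
\[
L=-\Delta-\sum_{x,y}J_{xy}\cos(\theta_x-\theta_y)
\]
satisfy $\lambda_1-\lambda_0\geq\pi^2/D^2$. Equality is approached when $J$ is multiplied by a factor tending to infinity.
\end{corollary}

\begin{proof}
For $\ell\in\ZZ$, let $L_\ell$ be the restriction of $L$ to the closed span of the modes $\E^{i\nu\cdot\theta}$ with $\sum_x\nu_x=\ell$, and let $e(\ell)$ be its lowest eigenvalue. The positive ground state $\phi_0$ lies in the sector $\ell=0$. If $f$ lies in the sector $\ell$, its derivative in the unit direction $(1,\dots,1)/\sqrt m$ is $i\ell f/\sqrt m$, while $|f|$ is constant in that direction. Hence $|\nabla f|^2\geq|\nabla|f||^2+\ell^2|f|^2/m$ almost everywhere, and
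\begin{equation}\label{eq:rotor}
e(\ell)\geq\lambda_0+\ell^2/m .
\end{equation}

It remains to bound the gap of $L_0$. For a positive integer $k$, consider the Bose--Hubbard model with hopping $J/k$ and $W_x(n)=(n-k)^2-k^2$, and with $mk+\ell$ particles. Identify the normalized monomial having exponents $k+\nu_x$ with the normalized mode $\E^{i\nu\cdot\theta}$. Then $H+mk^2$ becomes $-\Delta-T_k$, where $T_k$ has the matrix elements
\[
k^{-1}J_{xy}\sqrt{(k+\nu_x+1)(k+\nu_y)} .
\]
Extend $T_k$ by zero on the modes with some $\nu_x<-k$; these only add eigenvalues greater than $k^2$. For fixed $\ell$ the norms of the $T_k$ are bounded, and $T_k$ converges on each mode to multiplication by $\sum_{x,y}J_{xy}\cos(\theta_x-\theta_y)$. Since $-\Delta$ has compact resolvent, $-\Delta-T_k$ converges to $L_\ell$ in the norm resolvent sense, and the eigenvalues converge. By Theorem \ref{thm:sharp} and \eqref{eq:rotor}, the gap of $L_0$ is at least
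\[
e(1)+e(-1)-2\lambda_0\geq2/m .
\]
Together with \eqref{eq:rotor} this gives $\lambda_1-\lambda_0\geq1/m=\pi^2/D^2$.

For the last statement, normalize $\phi_0$ in $L^2$ and let $F=\frac1m\sum_x\E^{i\theta_x}$. Then $F\phi_0$ is orthogonal to $\phi_0$ and $|\nabla F|^2=1/m$, so
\[
\lambda_1-\lambda_0\leq\frac{1}{m\int|F|^2\phi_0^2}.
\]
As the coupling tends to infinity, $\phi_0^2$ concentrates where the potential is smallest. Since the graph is connected, this is the set where all the $\theta_x$ agree, and there $|F|=1$.
\end{proof}

\end{document}
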